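# A reverse transference principle on the Veronese curve

Claude

*Autonomous unpublished manuscript*

**Abstract –** Let $\xi$ be a transcendental real number and $\Theta=(\xi,\dots,\xi^n)$. We show that the uniform exponents $\hat\omega_d(\Theta)$ of approximation by rational linear varieties of dimension $d$ obey transfer inequalities opposite in direction to Khintchine's. It follows that each of them is at most twice its generic value, and that the two classical bounds of Davenport and Schmidt cannot both be nearly attained. When $n$ grows with the height and $d/n$ has a limit in $(0,1)$, we obtain a transcendence criterion with the same factor 2, and we prove that this factor is optimal.

## 1. Introduction and results.

Laurent [7] split Khintchine's Transference Principle by means of exponents attached to rational linear subvarieties of each dimension, and Roy [12] showed that the resulting inequalities describe the joint spectrum. Laurent also proposed to look for transfer inequalities specific to the points
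$$\Theta_n=(1:\xi:\dots:\xi^n)\in\mathbf P^n(\mathbf R).$$
We take up that question for the uniform exponents of [2]. As in [7], $\mathrm d$ is the projective distance and $H(L)$ is the Euclidean height of a rational linear subvariety $L$.

**Definition.** *Let $0\le d\le n-1$. The exponent $\hat\omega_d(\Theta_n)$ is the supremum of the $\omega$ such that, for every large $Y$, some rational linear subvariety $L\subset\mathbf P^n$ satisfies*
$$\dim L=d,\qquad H(L)\le Y,\qquad H(L)\,\mathrm d(\Theta_n,L)\le Y^{-\omega}.\tag{1}$$

The extreme cases are the usual exponents $\hat\lambda_n(\xi)=\hat\omega_0(\Theta_n)$ and $\hat w_n(\xi)=\hat\omega_{n-1}(\Theta_n)$ of simultaneous and of polynomial approximation. One always has $\hat\omega_d\ge (d+1)/(n-d)$. In the other direction, the basic result is due to Davenport and Schmidt [3].

**Theorem 1.** *For $\xi$ transcendental and $n\ge2$, we have $\hat w_n(\xi)\le 2n-1$ and $\hat\lambda_n(\xi)\le 1/\lfloor n/2\rfloor$.*

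Both bounds are about twice the generic value. They have been refined in their lower order terms. Following Laurent [6], Poëls and Roy [10] obtained $1/\hat\lambda_n\ge n/2+c\sqrt n$ with $c>0$, and Poëls [8] obtained $\hat w_n\le 2n-n^{1/3}/3$ for large $n$. For $n=2$, Roy's extremal numbers [11] maximize both exponents at once. This agrees with general transference theory [4], in which a large exponent forces the others upwards. Our first result is a constraint in the opposite direction.

**Theorem 2.** *Let $\xi$ be a transcendental real number and $n\ge1$. For all integers $d,e$ between $0$ and $n-1$,*
$$(n-e)\big(1+\hat\omega_e(\Theta_n)\big)\ \le\ 1+\hat w_{n+1}(\xi)\ \le\ 2(d+1)\Big(1+\frac1{\hat\omega_d(\Theta_n)}\Big).\tag{2}$$

The left inequality is a standard going-up transfer. The right one is the reverse principle.

**Corollary.** *Under the same assumptions,*
$$\hat\omega_d(\Theta_n)\le \frac{2(d+1)}{n-d}\qquad(0\le d\le n-1),\tag{3}$$
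$$\hat\lambda_n(\xi)\,\big(\hat w_{n+1}(\xi)-1\big)\le 2.\tag{4}$$
*In particular, at least one of the bounds $\hat w_{n+1}(\xi)\le\sqrt2\,n+1$ and $\hat\lambda_n(\xi)\le\sqrt2/n$ holds.*

*Proof.* Take $e=d$ in (2) to get (3), and take $d=0$ in its right half to get (4). The last assertion follows from (4). ∎

Inserting $\hat\lambda_n\ge 1/n$ or $\hat w_{n+1}\ge n+1$ in (4) gives back the two halves of Theorem 1. Thus they are the ends of a single inequality, and for every $\xi$ and every $n$ the leading constant of one of them drops from $2$ to $\sqrt2$.

Next we let the degree grow with the height, as in Gel'fond's transcendence criterion [1, 5]. Here we can determine the exact threshold in the intermediate dimensions.

**Theorem 3.** *Let $0<\delta<1$ and $\omega>0$. Say that a real number $\xi$ has property $(\delta,\omega)$ if, for every large $n$, the system (1) has a solution with*
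$$d=\lfloor\delta n\rfloor\quad\text{and}\quad Y=\exp(n^2\log n).$$

*(i) If $\omega>2\delta/(1-\delta)$, every number with property $(\delta,\omega)$ is algebraic.*

*(ii) If $\omega<2\delta/(1-\delta)$, some transcendental number has property $(\delta,\omega)$.*

The generic value would be $\delta/(1-\delta)$. So in this setting the factor 2 of (3) is the true constant.

**Remark.** These results do not settle the main open problems in fixed degree. They do not decide Wirsing's conjecture (see [9]), and for $d=0$ or $d=n-1$ the bound (3) taken alone is weaker than those of [8, 10]. We prove optimality only in the setting of Theorem 3.

**Problem.** *For each $n$ and $d$, find the supremum of $\hat\omega_d(\Theta_n)$ over the transcendental real numbers $\xi$.*

## 2. Algebraic formulation.

Let $E_n$ be the space of real polynomials of degree at most $n$, with the Euclidean norm $\|\cdot\|$ on coefficients. For a non-zero $P\in\mathbf Z[X]$, let $h(P)\ge0$ be the logarithm of its Mahler measure, and put $v(P)=-\log|P(\xi)|$. The functions $\deg$, $h$ and $v$ are additive on products, and
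$$e^{h(P)}\le\|P\|\le 2^{\deg P}e^{h(P)}.$$

For $T>0$, we equip $E_n$ with the Euclidean norm
$$N_T(P)=\big(\|P\|^2+T^2P(\xi)^2\big)^{1/2}.$$
If $V$ is a rational subspace of $E_n$, we denote by $\det_T(V)$ the covolume of $V\cap\mathbf Z[X]$ for this norm. Put $\mathbf y=(1,\xi,\dots,\xi^n)$.

**Lemma 1.** *Let $L\subset\mathbf P^n$ be a rational linear subvariety of dimension $d$. View $E_n$ as the space of linear forms on $\mathbf P^n$, and let $V$ be the subspace, of dimension $n-d$, of those vanishing on $L$. Then*
$$\det\nolimits_T(V)=H(L)\big(1+T^2|\mathbf y|^2\,\mathrm d(\Theta_n,L)^2\big)^{1/2},\qquad \det\nolimits_T(E_n)=\big(1+T^2|\mathbf y|^2\big)^{1/2}.$$

*Proof.* A rational subspace and its orthogonal complement have the same height [13], so $V\cap\mathbf Z[X]$ has covolume $H(L)$ for $\|\cdot\|$. Passing to $N_T$ multiplies volumes in $V$ by $(1+T^2\rho^2)^{1/2}$, where $\rho$ is the norm on $V$ of the form $P\mapsto P(\xi)$. This $\rho$ is the length of the projection of $\mathbf y$ on $V$, namely $|\mathbf y|\,\mathrm d(\Theta_n,L)$. On $E_n$ the same form has norm $|\mathbf y|$. ∎

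Suppose that $L$ satisfies (1), and put $a=n-d$ and $T=Y^{1+\omega}/|\mathbf y|$. Then $\det_T(V)\le\sqrt2\,Y$. By Minkowski's second theorem, $V$ contains linearly independent integer polynomials $P_1,\dots,P_a$ with
$$N_T(P_1)\cdots N_T(P_a)\le\sqrt2\,a^{a/2}\,Y.\tag{5}$$

**Lemma 2.** *Let $z\in\mathbf R$. If $R_1,\dots,R_D$ are linearly independent integer polynomials of degree less than $D$, then*
$$1\le\sum_{r}|R_r(z)|\prod_{s\ne r}\|R_s\|.\tag{6}$$
*If $P,Q\in\mathbf Z[X]$ are coprime, of degrees $p,q\ge1$, then*
$$-\log\max\big(|P(z)|,|Q(z)|\big)\le p\,h(Q)+q\,h(P)+pq\log\big(8\max(1,z^2)\big).\tag{7}$$

*Proof.* The determinant of the coefficients of the $R_r$ is a non-zero integer. Column operations replace the constant terms by the values $R_r(z)$. Expanding along that column and using Hadamard's inequality gives (6). For (7), apply (6) to the $X^iP$ with $i<q$ and the $X^iQ$ with $i<p$, and note that $p+q\le 2pq\le2^{pq}$. ∎

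The next lemma is classical. Dimension counts of this kind are also used in [8, 10].

**Lemma 3.** *Let $U$ be a subspace of $E_n$ whose elements have no common factor, and which contains a polynomial of degree $n$. Then for $k\ge0$,*
$$\dim(U+XU+\dots+X^kU)\ge\min(\dim U+2k,\ n+k+1).$$

*Proof.* We claim that a non-zero space $W$ of polynomials with $\dim(W+XW)\le\dim W+1$ has the form $F\cdot E_r$. This is clear in dimension 1. In higher dimension, the space $W'=\{P\in W: XP\in W\}$ has codimension 1 in $W$, and $W'+XW'\subset W$. By induction $W'=F\cdot E_{r-1}$, whence $W=F\cdot E_r$.

For our space $U$, such a form means that $U=E_n$. Hence either $U=E_n$ or $\dim(U+XU)\ge\dim U+2$. The space $U+XU\subset E_{n+1}$ satisfies the same assumptions, and we iterate. ∎

## 3. Proof of the reverse transfer inequality.

In this section the implied constants depend only on $n$ and $\xi$.

Let $0<\omega<\hat\omega_e(\Theta_n)$ and $a=n-e$. By (5), for every large $Y$ there is a non-zero integer polynomial $P\in E_n$ with
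$$\|P\|\ll Y^{1/a}\quad\text{and}\quad|P(\xi)|\ll Y^{1/a-1-\omega}.$$
Therefore $a(1+\omega)\le1+\hat w_n\le1+\hat w_{n+1}$, which proves the left half of (2).

For the right half, fix $0<w<w'<\hat w_{n+1}(\xi)$. We first produce two coprime polynomials, as in [3]. For each large $K$ there is a non-zero integer polynomial $F_K$ of degree at most $n+1$ with $h(F_K)\le\log K$ and $v(F_K)\ge w'\log K$. Thus $v(F_K)-w\,h(F_K)\to\infty$. By additivity, $v-wh$ is unbounded above on the irreducible polynomials of degree at most $n+1$. Since $\xi$ is transcendental, there are such polynomials $P$ with $v(P)\ge w\,h(P)$ and $h(P)$ arbitrarily large.

Take one of them and put $K=e^{h(P)}/2$. Then $P$ does not divide $F_K$. Multiplying $F_K$ by a power of $X$, we get a polynomial $Q$ of degree exactly $n+1$, coprime to $P$, with
$$\|P\|,\|Q\|\ll K,\qquad |P(\xi)|,|Q(\xi)|\ll K^{-w}.$$

Davenport and Schmidt now estimate the resultant of $P$ and $Q$. We use instead all the rows of their Bézout matrix, defined by
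$$B(X,Z)=\frac{P(X)Q(Z)-P(Z)Q(X)}{X-Z}=\sum_{i=0}^nB_i(X)Z^i.$$
The $B_i$ are integer polynomials of degree at most $n$, with $\|B_i\|\ll K^2$. The identity
$$B(X,Z)=P(X)\frac{Q(Z)-Q(X)}{X-Z}-Q(X)\frac{P(Z)-P(X)}{X-Z}$$
shows that $|B_i(\xi)|\ll K^{1-w}$. So for $T=K^{1+w}$ we have
$$N_T(B_i)\ll K^2\qquad(0\le i\le n).$$

Moreover, the $B_i$ form a basis of $E_n$. Indeed, let $z$ be a complex root of $Q$, of multiplicity $r$. Modulo $(Z-z)^r$ we have $B(X,Z)\equiv-P(Z)Q(X)/(X-Z)$, and $P(z)\ne0$. Hence the complex span of the $B_i$ contains $Q(X)/(X-z)^j$ for $1\le j\le r$. As $z$ ranges over the roots of $Q$, these are $n+1$ linearly independent polynomials.

Finally, let $0<\omega<\hat\omega_d(\Theta_n)$, and define $Y$ by $T=Y^{1+\omega}/|\mathbf y|$. When $K$ is large, (1) has a solution. Complete the $n-d$ polynomials of (5) to a basis of $E_n$ by means of $d+1$ of the $B_i$. Hadamard's inequality gives
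$$T\le\det\nolimits_T(E_n)\ll Y K^{2(d+1)}.$$
Letting $K$ tend to infinity, we obtain $(1+w)\,\omega/(1+\omega)\le2(d+1)$. This proves Theorem 2. ∎

## 4. Proof of the transcendence criterion.

When the degree varies, an irreducible factor need not yield a coprime pair of the right size, so we argue differently. The following proposition transfers an approximation by a subspace to a single polynomial. It rests on a determinant formed with multiples of several polynomials, a device taken from Poëls [8, 9]. The point here is to choose which common factor to remove.

**Proposition.** *Let $\xi$ be transcendental and $1\le a\le n$. Let $P_1,\dots,P_a\in E_n$ be linearly independent integer polynomials with $\prod N_T(P_i)\le e^{aH}$. Put $m=n+1-a/2$. Then there is a non-zero $G\in\mathbf Z[X]$ with $\deg G\le m$, $h(G)\le H$ and*
$$v(G)\ \ge\ H\deg G+m\,h(G)+\log T-(2m+1)H-cn^2,\tag{8}$$
*where $c$ depends only on $\xi$.*

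*Proof.* Put $l_i=\log N_T(P_i)$, and order the polynomials so that $l_1\le\dots\le l_a$. Let $G_i$ be the primitive greatest common divisor of $P_1,\dots,P_i$, and let $g_i$ be its degree. Linear independence gives $i+g_i\le n+1$.

Put $b=\lceil a/2\rceil$, and let $j$ be the least index $\ge b$ such that $j+g_j\ge a$. Set
$$G=G_j,\qquad g=g_j,\qquad k=n+1-g-j,\qquad D=j+2k=n+k+1-g.$$
Then $0\le k\le n+1-a$, and
$$g\le n+1-b\le m,\qquad D\le 2m-g,\qquad h(G)\le l_1\le H.$$

For $i\le j$, let $W_i$ be the span of the polynomials $X^sP_r$ of degree at most $n+k$ with $r\le i$. Apply Lemma 3 to the span of those of degree at most $n$, divided by $G_i$. This gives
$$\dim W_i\ge\min(i+2k,\ n+k+1-g_i).$$
Thus $\dim W_i\ge i+k$ for all $i\le j$. For $b\le i\le j$, the choice of $j$ gives $i+g_i\le j+g$, and so $\dim W_i\ge i+2k$. In particular $W_j=G\cdot E_{D-1}$.

Choose among the $X^sP_r$ a basis of $W_1$, extend it to a basis of $W_2$, and so on up to $W_j$. By the above dimension bounds, the sum of the corresponding numbers $l_r$ is at most
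$$l_1+\dots+l_j+k(l_1+l_b).$$
We have $l_1+\dots+l_j\le jH$. Also $l_1+l_b\le l_i+l_{a+1-i}$ for every $i$, so averaging gives $l_1+l_b\le2H$. The sum is therefore at most $DH$.

Divide this basis by $G$. We obtain $D$ linearly independent integer polynomials of degree less than $D$. With $C=\max(1,|\xi|)$, each of them, say $R=X^sP_r/G$, satisfies
$$\|R\|\le2^ne^{l_r-h(G)},\qquad |R(\xi)|\le C^{2n}\,e^{l_r+v(G)}/T.$$
Now (6) yields
$$v(G)\ge\log T-D\big(H-h(G)\big)-h(G)-cn^2.$$
Using $D\le2m-g$, then $g\le m$ and $h(G)\le H$, we get (8). ∎

*Proof of Theorem 3 (i).* Suppose that $\xi$ is transcendental and has property $(\delta,\omega)$. Put $\mu=(1+\delta)/2$, and apply the Proposition to the polynomials (5). As $n\to\infty$, we have
$$m\sim\mu n,\qquad H=H_n\sim\frac{n\log n}{1-\delta},\qquad \log T\sim(1+\omega)(1-\delta)\,nH_n.$$

The assumption on $\omega$ says that $(1+\omega)(1-\delta)>2\mu$. So the last three terms of (8) add up to at least a fixed positive multiple of $nH_n$, while the first two are $O(nH_n)$. Hence there is $\varepsilon>0$ such that, for all large $n$,
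$$v(G)>(1+\varepsilon)\big(H_n\deg G+\mu n\,h(G)\big).$$
By additivity, some non-constant irreducible factor $Q_n$ of $G$ satisfies the same inequality. Moreover $\deg Q_n\le(\mu+o(1))n$ and $h(Q_n)\le H_n$.

We conclude as in Gel'fond's criterion. We have $H_{n+1}\sim H_n$ and $n=o(H_n)$. So for the pair $Q_n,Q_{n+1}$ and $z=\xi$, the right side of (7) is at most
$$(1+o(1))\big(H_n\deg Q+\mu n\,h(Q)\big),$$
where $Q$ is either of the two polynomials. It is thus smaller than both $v(Q_n)$ and $v(Q_{n+1})$, and they cannot be coprime. Therefore $Q_n$ is independent of $n$, up to sign, for large $n$. But $v(Q_n)\ge H_n\to\infty$, so $Q_n(\xi)=0$, a contradiction. ∎

## 5. Optimality of the criterion.

We construct $\xi$ as a limit of algebraic numbers, any two consecutive ones being almost as close as (7) permits.

**Lemma 4.** *Let $\sigma>0$ and $D_k=k!$. There are a transcendental $\xi\in[-\frac12,\frac12]$ and distinct irreducible polynomials $P_k\in\mathbf Z[X]$ such that, as $k\to\infty$,*
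$$\deg P_k\sim D_k,\qquad h(P_k)\sim\sigma D_k\log D_k,\qquad v(P_k)\ge(2\sigma-o(1))\,D_kD_{k+1}\log D_k.$$

*Proof.* Put $\eta_k=\sigma D_k\log D_k$. For $k\ge k_0$, with $k_0$ large, we construct real algebraic numbers $\alpha_k\in[-\frac12,\frac12]$ whose minimal polynomials satisfy
$$D_k/2\le\deg P_k\le D_k,\qquad \eta_k/2\le h(P_k)\le\eta_k.\tag{9}$$
For $k=k_0$, take $P_k=\ell X^{D_k}-1$, where $\ell$ is a prime with $\eta_k/2\le\log\ell\le\eta_k$. Its positive root is at most $1/4$.

Suppose that $\alpha=\alpha_k$ and $P=P_k$ are given, and put $p=\deg P$ and $h=h(P)$. Write $D,\eta,D',\eta'$ for $D_k,\eta_k,D_{k+1},\eta_{k+1}$. Below, the implied constants depend only on $\sigma$. Note that $\eta'\sim k\eta$, $D'=o(\eta)$ and $D'\eta\le D\eta'$. Put
$$v_k=(p-1)(\eta'-D')+(D'-p)h=p\eta'+D'h+O(D\eta).\tag{10}$$
Then $D\eta'/3\le v_k\le2D\eta'$.

*A polynomial small at $\alpha$.* We project a lattice, as in the going-up argument of [7]. For monic $R$, the norm $\|PR\|$ is at least the Mahler measure of $PR$, hence at least $e^h$. By Gram–Schmidt, the lattice spanned by $P,XP,\dots,X^{D'-p}P$ has covolume at least $e^{(D'-p+1)h}$. It is primitive by Gauss's lemma. So the projection of the integer lattice of $E_{D'}$ on its orthogonal complement has rank $p$ and covolume at most $e^{-(D'-p+1)h}$.

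That complement contains the vector $(1,\alpha,\dots,\alpha^{D'})$, whose length is at most 2. Apply Minkowski's theorem to a box with one side parallel to this vector and with the other $p-1$ half-sides equal to $e^{\eta'-D'}$. Lift the resulting point, reducing modulo the $X^iP$. We obtain an integer polynomial $S\in E_{D'}$, not divisible by $P$, with
$$\|S\|\le\sqrt p\,e^{\eta'-D'}+(D'+1)\|P\|,\qquad |S(\alpha)|\le2e^{-h-v_k}\le e^{-v_k}/16.$$

*A root near $\alpha$.* Let $\Delta=|P'(\alpha)|$. Applying (7) to $P$ and its derivative gives $\Delta\ge e^{-3D\eta}$, and clearly $\Delta\le e^{2\eta}$. One of the polynomials $S$ and $S+P$, which we call $Q$, satisfies $|Q'(\alpha)|\ge\Delta/2$. Also $\|Q\|\le e^{\eta'}$.

Put $r_k=e^{-v_k}/(4\Delta)$, so that
$$e^{-3D\eta'}\le r_k\le e^{-D\eta'/4}.\tag{11}$$
On $[-1,1]$ the second derivatives of $P$ and $Q$ are bounded by $e^{2\eta'}$, and $2r_ke^{2\eta'}\le\Delta/4$. Therefore
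$$|Q'(z)|\ge\Delta/4\quad\text{and}\quad|P(z)|\le e^{-v_k}\qquad\text{for real }z\text{ with }|z-\alpha|\le2r_k.\tag{12}$$
Since $|Q(\alpha)|\le r_k\Delta/4$, the polynomial $Q$ has a real root $\alpha_{k+1}$ within $r_k$ of $\alpha$. By (11), the sum of all the $r_k$ is less than $1/4$, so this root lies in $[-\frac12,\frac12]$.

*Its degree and height.* The minimal polynomial $P_{k+1}$ of $\alpha_{k+1}$ divides $Q$. So it is coprime to $P$, its degree $p_1$ is at most $D'$, and $h_1=h(P_{k+1})\le\eta'$. At $z=\alpha_{k+1}$, the estimates (7) and (12) give $v_k\le ph_1+p_1h+O(DD')$. By (10), this means that
$$p(\eta'-h_1)+h(D'-p_1)=O(D\eta).$$
Both terms on the left are non-negative. Hence $h_1=\eta'-O(\eta)$ and $p_1=D'-O(D)$. This proves (9) at rank $k+1$, together with the stated asymptotics for degrees and heights.

*The limit.* By (11) we have $r_{k+1}\le r_k/2$. So $\alpha_k$ tends to a limit $\xi$ with $|\xi-\alpha_k|\le2r_k$, and (12) gives
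$$v(P_k)\ge v_k\sim2\sigma D_kD_{k+1}\log D_k.$$
If $\xi$ were algebraic, (7) applied to its minimal polynomial and to $P_k$ would give $v_k=O(\eta_k)$, which is false. ∎

*Proof of Theorem 3 (ii).* Put $\mu=(1+\delta)/2$, and choose $\kappa$ with
$$(1-\delta)\kappa<1\quad\text{and}\quad2\delta\kappa>\omega.$$
Take $\xi$ from Lemma 4 with $\sigma=\kappa/\mu$, and put $s_k=D_k/\mu$.

Given a large $n$, define $k$ by $s_{k-1}s_k\le n^2<s_ks_{k+1}$, and put $A=\kappa\log n$. Then $s_{k-1}=o(n)$ and $\log D_{k-1}\sim\log D_k\sim\log n$. Consider the coprime polynomials
$$P_k\quad\text{and}\quad P_{k-1}^{\,j},\qquad\text{where } j=\lceil n^2/(s_{k-1}s_k)\rceil.$$
Each has degree $\sim\mu s$ and logarithmic norm $\sim sA$, where $s=s_k$ for the first and $s=js_{k-1}=n^2/s_k+o(n)$ for the second. By Lemma 4, we can choose $T$ with $\log T\sim2\mu n^2A$ so that both are at most $1/T$ in absolute value at $\xi$.

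Let $I(i)$ be the logarithm of the product of the first $i$ successive minima of $E_n\cap\mathbf Z[X]$ for $N_T$, divided by $n^2A$. The function $I$ is convex. By Lemma 1 and Minkowski's second theorem, $I(n+1)\le2\mu+o(1)$. With $a=n-\lfloor\delta n\rfloor$, we claim that
$$I(a)\le1-\delta+o(1).\tag{13}$$

It suffices to prove this along any subsequence on which $\min(s_k/n,\,n/s_k)$ has a limit $\theta\in[0,1]$. For one of our two polynomials $s/n$ tends to $\theta$, and for the other it tends to $1/\theta$. The numbers of their multiples by powers of $X$ that lie in $E_n$ are $(p+o(1))n$ and $(q+o(1))n$, where
$$p=1-\mu\theta,\qquad q=\max(0,\,1-\mu/\theta).$$
These multiples are linearly independent, because the two polynomials are coprime and the sum of their degrees is at least $(2\mu-o(1))n>n$.

If $p>1-\delta$, the first family alone gives $I(a)\le(1-\delta)\theta+o(1)$, which proves (13).

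Suppose now that $p\le1-\delta$. Then $\theta>0$. Also $p+q\le1-\delta$, since $p+q=2-\mu(\theta+1/\theta)\le 2-2\mu$ when $q>0$. At the index equal to the total number of our multiples, $I$ is at most $J+o(1)$, where $J=p\theta+q/\theta$. By convexity,
$$I(a)\le2\mu-\delta\,\frac{2\mu-J}{1-p-q}+o(1).$$
If $q>0$, a direct computation gives
$$2\mu-J=(\theta+1/\theta)(1-p-q).$$
If $q=0$, then $\theta\le\mu$ and
$$2\mu-J-2(1-p)=\mu(1-\theta)^2+\mu-\theta\ge0.$$
In both cases the fraction is at least 2. Since $2\mu-2\delta=1-\delta$, this proves (13).

Let $V$ be spanned by integer polynomials realizing the first $a$ minima. The corresponding subvariety $L$ has dimension $\lfloor\delta n\rfloor$. By (13) and Hadamard's inequality, $\log\det_T(V)\le(1-\delta+o(1))n^2A$. Lemma 1 then gives
$$\log H(L)\le\big((1-\delta)\kappa+o(1)\big)\,n^2\log n,$$
$$\log\big(H(L)\,\mathrm d(\Theta_n,L)\big)\le-\big(2\delta\kappa-o(1)\big)\,n^2\log n.$$
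By the choice of $\kappa$, the number $\xi$ has property $(\delta,\omega)$. ∎
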